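\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title{Long twists and additivity of the crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an additivity theorem for the crossing number in which one
summand is arbitrary. For every knot $J$ and all sufficiently large odd
$n$, the sum of $J$ and the torus knot $T(2,n)$ has crossing number
$\cro(J)+n$. The torus knot may be replaced by a highly twisted positive
knot, and $J$ may be replaced by any knotoid in $S^2$.
\end{abstract}
\maketitle

\section{Introduction}

Two knot diagrams placed side by side give a diagram of the connected
sum. Whether this is always the most economical way to draw the sum is
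one of the oldest questions about knots \cite[Problem 1.65]{Ki}. For
certain links the question is easy. Suppose that an arbitrary knot $J$ is
tied in one component of the torus link $T(2,2n)$. In any diagram of the
result, the linking number accounts for $2n$ crossings between the two
components, and the knotted component crosses itself at least $\cro(J)$
times. No crossing is counted twice, and we never need to know $\cro(J)$.
For the knot $T(2,2n+1)$ there is no such way to sort the crossings.

The idea of this paper is that a long twist can be recognized in every
diagram with nearly the minimal number of crossings. Having found the
twist, we erase one of its crossings. This turns the knot into a link, and
the argument above applies. We obtain
$$\cro(J+T(2,n))=\cro(J)+n$$
for every knot $J$ and all sufficiently large odd $n$, together with a
similar formula for highly twisted positive knots. The proof works in
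Turaev's semigroup of knotoids \cite{Tu}, so that $J$ may be any knotoid in
$S^2$.

Additivity was known when both summands are alternating
\cite{Ka,Mu,Th} or adequate \cite{LT}, when both are torus knots
\cite{Di,Gr}, and for certain Whitehead doubles summed with adequate knots
\cite{KL}. These results restrict both summands, because they compute the
two crossing numbers from other invariants. For arbitrary summands, Lackenby
\cite{La} proved additivity up to the factor $152$. A proof of additivity
for all knots is announced in the preprint \cite{Kaw}; we have not verified
it and make no use of it.

Our theorem does not settle the general question. The required length of
the twists depends on $J$, and the proof gives no estimate for it. In
particular, we do not determine the crossing number of the sum of an
arbitrary knot and a trefoil.

Several ingredients come from earlier work. Crossing numbers are bounded
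through Seifert circles in \cite{Di,Gr}, and Baker and Motegi \cite{BM}
apply this bound to twist families. Positive braids of nearly maximal
signature were studied by Baader \cite{Baa} and Liechti \cite{Li}. The
reduction of a class of diagrams to finitely many diagrams with variable
twists goes back to Stoimenow \cite{St}. Crossings of links are counted by
linking numbers in \cite{MSS}. Our use of the indices of crossings of a
knotoid diagram is close to the arguments of \cite{GK,KT}.

We state the results in Section~\ref{s2}. In Section~\ref{s3} we show that
a nearly minimal diagram consists of a bounded number of twists.
Section~\ref{s4} contains two lemmas on 3-manifolds which serve to identify
these twists. The theorems are proved in Section~\ref{s5}.

\section{Twisted knots and their products with knotoids}\label{s2}

\subsection{Knotoids}\label{s21}
Knots and links are oriented, $+$ is the connected sum, and $\cro$ is the
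number of crossings of a diagram or the crossing number of a knot or
knotoid. Knotoids are taken in $S^2$, and we follow the notation of
\cite{Tu}. A knot $\kappa$ determines a knotoid $\kappa^\bullet$. A knotoid
$k$ determines knots $k_-$ and $k_+$ by closing a diagram with an arc,
called a shortcut, which passes under or over the diagram. Clearly,
\begin{equation}\label{sub}
\cro(k_1k_2)\le\cro(k_1)+\cro(k_2),\qquad \cro(\kappa^\bullet)\le\cro(\kappa).
\end{equation}
The second inequality is an equality, as conjectured by Turaev and proved by
G\"ug\"umc\"u and Kauffman \cite{GK}.

We need two theorems from \cite{Tu}. By \cite[Theorem 6.2]{Tu}, knotoids
correspond bijectively to theta-curves $e_-\cup e_0\cup e_+\subset S^3$
in which the circle $\theta_0=e_-\cup e_+$ is unknotted. We write $t(k)$
for the theta-curve of $k$. Multiplication by $\kappa^\bullet$ corresponds
to tying $\kappa$ in the edge $e_0$. By \cite[Theorem 4.2]{Tu}, prime
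decompositions of knotoids are unique up to commuting knots past the other
factors. In particular, $k_1\kappa^\bullet=k_2\kappa^\bullet$ implies
$k_1=k_2$.

\subsection{Twists and crossing disks}
A {\it twist} in a diagram is a copy of the 2-braid $\sigma_1^a$ with
$a\ge1$. Thus its two strands run in the same direction and all its
crossings are positive.

A {\it crossing disk} for a link is an embedded disk meeting the link
transversely in two interior points of the same sign. Its boundary is a
{\it crossing circle}. For a theta-curve we require that the disk meet only
$e_0$. Every twist in a diagram has an obvious crossing disk, transverse
to its two strands.

Along a crossing disk we may insert a positive or a negative half-twist.
Erasing one crossing of a twist amounts to a negative half-twist along its
disk. The insertion of $t$ full twists depends only on the crossing circle,
since it is the result of $(-1/t)$-surgery on that circle. A half-twist may
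depend on the disk.

\subsection{Twisted families}\label{s23}
Let $E$ be a link diagram in $S^2$ such that all crossings are positive and
no component crosses itself. Pick $m\ge1$ disjoint small disks in $S^2$,
called {\it sites}. We require that each site meet $E$ in two parallel arcs
which have the same direction and belong to different components. For
positive integers $a=(a_1,\dots,a_m)$, let $E(a)$ be the diagram obtained
by inserting $\sigma_1^{a_i}$ at the $i$-th site. It has $\cro(E)+|a|$
crossings, where $|a|=\sum_i a_i$.

Fix the parities of the $a_i$ and suppose that $E(a)$ represents a knot
$\kappa_a$. Let $\Delta_i$ be the crossing disk of the $i$-th twist and
$c_i=\partial\Delta_i$. Up to homeomorphism, the exterior $M$ of
$\kappa_a\cup c_1\cup\dots\cup c_m$ does not depend on $a$. We call the
family $\{\kappa_a\}$ {\it admissible} in the following two cases:

(H) the manifold $M$ is hyperbolic;

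(T) $E$ consists of two concentric circles and $m=1$, so that
$\kappa_a=T(2,a_1)$.

For example, take a prime twist-reduced knot diagram with at least two
twist regions, each of which is a twist in our sense with at least two
crossings. Let $E$ be the union of its Seifert circles, with one site for
each twist region. Then $M$ is the exterior of a fully augmented link and
is hyperbolic, see \cite[Chapter 7]{Pu}. So the knots obtained by
lengthening all the twists of such a diagram form an admissible family.

\subsection{The main theorems}

\begin{theor}\label{th1}
Let $\{\kappa_a\}$ be an admissible family and let $k$ be any knotoid in
$S^2$. There is an integer $a_0$ such that, whenever $a_i\ge a_0$ for
all~$i$,
$$\cro(k\,\kappa_a^\bullet)=\cro(k)+\cro(\kappa_a)
\quad\text{and}\quad \cro(\kappa_a)=\cro(E(a)).$$
\end{theor}

\begin{theor}\label{th2}
Let $\{\kappa_a\}$ be an admissible family and let $J$ be any knot. If all
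the $a_i$ are sufficiently large, then
$$\cro(J+\kappa_a)=\cro(J)+\cro(\kappa_a).$$
In particular, $\cro(J+T(2,n))=\cro(J)+n$ for all but finitely many odd
$n>0$.
\end{theor}

Theorem \ref{th2} follows from Theorem \ref{th1}. Indeed,
$$\cro(J+\kappa_a)\ge\cro(J^\bullet\kappa_a^\bullet)
=\cro(J^\bullet)+\cro(\kappa_a)=\cro(J)+\cro(\kappa_a),$$
and the opposite inequality is obvious.

The same method proves a case of the Enhanced Stable Crossing Number
Conjecture of Baker and Motegi \cite{BM}.

\begin{theor}\label{th3}
Let $c$ be a crossing circle for a knot $K$ such that $K\cup c$ is
hyperbolic. Let $K_n$ be obtained from $K$ by $n$ positive full twists
along $c$. Then $\cro(K_{n+1})=\cro(K_n)+2$ for all sufficiently large $n$.
\end{theor}

\section{Diagrams of nearly maximal signature}\label{s3}

\subsection{The signature}
We normalize the signature $\sigma$ so that $\sigma(T(2,n))=n-1$ for
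$n\ge1$. Two oriented band surgeries near a twist $\sigma_1^n$ split off the
link $T(2,n)$ and replace the twist by two parallel arcs. An oriented band
surgery changes the signature by at most $1$. Hence there is a constant
$B_0$, independent of $a$, such that
\begin{equation}\label{sig}
\sigma(\kappa_a)\ge|a|-B_0 .
\end{equation}
The signature of a knot never exceeds the number of crossings in a diagram.
The next lemma describes the diagrams for which the two numbers are close.

We say that a diagram is {\it $N$-simple} if it contains at most $N$ disjoint
twists which together include all but at most $N$ of its crossings.

\begin{lemma}\label{le1}
For every $B$ there is an $N$ such that any diagram $D$ of any knot $K$ with
$\cro(D)\le\sigma(K)+B$ is $N$-simple.
\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $B$. Let $D$ have $s$
Seifert circles, and let $\Sigma$ be the surface given by Seifert's
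algorithm. Since
$$\sigma(K)\le b_1(\Sigma)=\cro(D)-s+1,$$
we have $s\le B+1$. The symmetrized Seifert form on $H_1(\Sigma;\RR)$ is
positive definite on a subspace of dimension at least
$\sigma(K)\ge b_1(\Sigma)-B$. Therefore every subspace on which it is
negative definite has dimension at most $B$.

Suppose that we keep some Seifert circles and some of the crossings
joining them. The corresponding disks and bands form a Seifert surface for
the resulting diagram, and its first homology embeds in that of $\Sigma$.
We use this twice.

First, two circles joined by $j$ negative crossings give a negative definite
subspace of dimension $j-1$. Thus $j\le B+1$, and the total number of
negative crossings is bounded.

Next, consider distinct Seifert circles $S,S',S''$. Go once around $S$ and
record only the positive crossings joining $S$ to $S'$ or to $S''$. Suppose
that this cyclic record switches $r\ge2$ times from $S'$ to $S''$. By
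planarity, $S'$ and $S''$ lie on opposite sides of $S$. Keeping suitable
crossings, we obtain the closed 3-braid $(\sigma_1\sigma_2)^{r'}$ for any
$r'\le r$. For $r'=6j+1$ this is a torus knot with signature $8j$, see
\cite{GLM}, and its surface has first Betti number $12j$. This gives a
negative definite subspace of dimension $2j$. Hence $r$ is bounded.

The crossings cut the Seifert circles into arcs. Call an arc of $S$
{\it good} if the crossings at its ends are positive and join $S$ to the
same circle. Any other arc either ends at a negative crossing or gives a
switch in one of the records above. So the number of arcs which are not good
is bounded.

Let $x$ be a crossing joining $S$ and $S'$ such that the two arcs leaving
$x$ are good. The crossings joining $S$ and $S'$ occur in the same cyclic
order on both circles. Hence these two arcs end at the same crossing. As
$D$ is connected, they bound a bigon, and $x$ is followed by another
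positive crossing in a twist. This holds for all but a bounded number of
crossings $x$, which proves the lemma.
\end{proof}

\subsection{Knotoid diagrams}\label{s32}
Removing small neighborhoods of the endpoints, we regard a knotoid diagram
$D$ as an arc joining the two boundary circles of an annulus $A$. A crossing
of $D$ cuts a loop from this arc. The class of the loop in $H_1(A)=\ZZ$ is
the {\it index} of the crossing.

Lift the arc to the universal cover $\RR\times[0,1]$ of $A$. The
self-crossings of one lift correspond to the crossings of index zero. The
ends of the lift lie on the boundary of the strip and can be joined in the
plane without new crossings. The resulting knot depends only on the knotoid
$k$ represented by $D$; we denote it by $\widehat k$. The knot associated in
this way with $k\kappa^\bullet$ is $\widehat k+\kappa$.

\begin{lemma}\label{le2}
Fix a family $\{\kappa_a\}$ as in Section~\ref{s23}, a knotoid $k$, and a
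number $B$. There is an $N$ such that, for all $a$, every diagram $D$ of
$k\kappa_a^\bullet$ with $\cro(D)\le|a|+B$ is $N$-simple.
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded independently of $a$ and $D$. The diagram $D$
has at least $\sigma(\widehat k+\kappa_a)$ crossings of index zero. By
\eqref{sig}, the number $n$ of its remaining crossings is bounded.

Let $h$ be the least number of crossings of a shortcut with $D$. This is the
distance in the dual graph of $D$ between the regions containing the two
endpoints. For $j=1,\dots,h$, take the union of the regions at distance less
than $j$ from the first endpoint. Its frontier is a cycle modulo $2$ in $D$,
and this cycle is non-zero in $H_1(A;\ZZ/2\ZZ)$. These $h$ cycles have no
common edges.

The graph obtained from $D$ by deleting the crossings of non-zero index
lifts to the universal cover of $A$. So each of our cycles passes through a
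crossing of non-zero index. A crossing lies on at most two of the cycles.
Therefore $h\le2n$.

Adding the shortcut as an underpass, we obtain a diagram of $k_-+\kappa_a$
with at most $|a|+B+2n$ crossings. By \eqref{sig} and Lemma~\ref{le1}, it is
$N'$-simple for a bounded $N'$. The shortcut involves a bounded number of
its edges and crossings. Cutting the twists at these places, we obtain the
claim.
\end{proof}

\subsection{Sequences of simple diagrams}\label{s33}
Consider a sequence of $N$-simple diagrams $D_\nu$ with
$\cro(D_\nu)\to\infty$. Shorten each twist to one or two crossings,
preserving the parity of its length. Up to isotopy in $S^2$, this leaves
only finitely many diagrams with marked twists. Passing to a subsequence, we
may therefore assume the following. There is a fixed diagram $D_*$ with
$r\ge1$ marked twists such that $D_\nu$ is obtained from $D_*$ by adding
$t_j^\nu$ full twists to the $j$-th marked twist, and $t_j^\nu\to\infty$ for
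all $j$. Twists whose lengths stay constant are left in $D_*$ unmarked.

\subsection{Example}
The crossings of non-zero index in a knotoid diagram play the role of the
crossings between different components of a link. The sum of their signs is
invariant under the Reidemeister moves. For the knotoid $\varphi$ of
\cite{Tu}, which has two crossings, this sum is $\pm2$ and $\widehat\varphi$
is trivial. Therefore $\cro(\varphi J^\bullet)=2+\cro(J)$ for every knot $J$.
Theorem~\ref{th1} obtains a similar separation of crossings for certain
knots in place of $\varphi$.

\section{A digression on Dehn fillings and crossing disks}\label{s4}

\subsection{Recognizing crossing circles}
The exterior of a non-split link has a JSJ decomposition, unique up to
isotopy, whose pieces are hyperbolic or Seifert fibered; see \cite{Bu}. We
use Thurston's Dehn surgery theorem in the following form, see
\cite[Chapter E]{BP}. Fill some cusps of a hyperbolic manifold of finite
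volume along slopes tending to infinity. Then the filled manifolds are
eventually hyperbolic, the cores of the filling solid tori are geodesics
whose lengths tend to zero, and the lengths of all other primitive closed
geodesics stay above a positive constant.

Let $\Lambda$ be a non-split link with disjoint crossing disks bounded by
circles $\gamma_1,\dots,\gamma_r$. For $t=(t_1,\dots,t_r)$, insert $t_j$
positive full twists along the $j$-th disk, and let $X(t)$ be the exterior of
the resulting link. We view the $\gamma_j$ as curves in $X(t)$.

\begin{lemma}\label{le3}
For every sufficiently small $\varepsilon>0$ there is a $t_0$ with the
following property. Suppose that all $t_j\ge t_0$, and let $Q$ be a JSJ
piece of $X(t)$.

{\rm (i)} If $Q$ is hyperbolic, then its primitive closed geodesics of length
less than $\varepsilon$ form a link isotopic in $X(t)$ to the union of some
of the $\gamma_j$.

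{\rm (ii)} If $Q$ is the exterior of $T(2,n)$ with $n>1/\varepsilon$, then
its singular fiber of order $n$ is isotopic in $X(t)$ to one of the
$\gamma_j$.
\end{lemma}

\begin{proof}
Let $X$ be the exterior of $\Lambda\cup\gamma_1\cup\dots\cup\gamma_r$. It is
irreducible, because $\Lambda$ is non-split and every $\gamma_j$ links
$\Lambda$. The manifold $X(t)$ is obtained from $X$ by $(-1/t_j)$-fillings,
whose cores are the $\gamma_j$.

Suppose that an annulus in $X$ joins the longitudes of two circles
$\gamma_i$ and $\gamma_j$. Twisting along this annulus replaces $(t_i,t_j)$
by $(t_i+t_j,0)$. It does not change $X(t)$ or the link formed in $X(t)$ by
the circles other than $\gamma_j$. So we may discard $\gamma_j$. Repeating
this, we assume that there are no such annuli.

We claim that for large $t$ every JSJ piece $P$ of $X$ becomes, after
filling, an irreducible manifold with non-empty incompressible boundary. The
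boundary is non-empty because the components of $\Lambda$ are not filled.
For hyperbolic $P$ the claim follows from Thurston's theorem.

Let $P$ be Seifert fibered. Call a circle $\gamma_j$ adjacent to $P$
{\it regular} if its longitude is a fiber of $P$. There is at most one
regular circle, since two of them would be joined by a vertical annulus.
Filling a regular circle adds a regular fiber. Filling any other circle adds
a singular fiber whose order tends to infinity with $t_j$. So the filled
piece is Seifert fibered, and the claim can fail only if its base is a disk
with at most one cone point.

Suppose that this happens. As $P$ is neither a solid torus nor a thickened
torus, the number of its singular fibers plus the number of circles adjacent
to it is at least two. Hence there is a regular circle $\gamma_j$, and the
filled piece is a solid torus in $S^3$ whose core is a singular fiber of
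some order $p\ge2$. Then $\gamma_j$ is a $(p,q)$-cable of this core, and the
nearby fibers have linking number $pq\ne0$ with $\gamma_j$. But these fibers
are longitudes of $\gamma_j$, which have linking number zero with $\gamma_j$
both before and after the twisting. This contradiction proves the claim.

Thus the JSJ tori of $X$ remain incompressible in $X(t)$. The hyperbolic JSJ
pieces of $X(t)$ are therefore the filled hyperbolic pieces of $X$, and (i)
follows from Thurston's theorem. The Seifert pieces of $X(t)$ are unions of
filled Seifert pieces of $X$. In case (ii), $Q$ contains no essential tori,
so it is isotopic to a single filled piece. Its Seifert fibration is unique.
For small $\varepsilon$, the order $n$ exceeds the orders of all singular
fibers in the pieces of $X$. So the fiber of order $n$ is the core of a
filling.
\end{proof}

\subsection{Changing the disks}
A crossing circle can bound several non-isotopic crossing disks. The next
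lemma shows that this ambiguity is harmless for us. Given an admissible
family, let $I$ be the set of those $i$ for which $a_i$ is odd.

\begin{lemma}\label{le4}
Let $\Delta'_1,\dots,\Delta'_m$ be disjoint crossing disks for $\kappa_a$ with
$\partial\Delta'_i=c_i$. Let $L'$ be the link obtained from $\kappa_a$ by
negative half-twists along the disks $\Delta'_i$ with $i\in I$. Then all
components of $L'$ are unknotted, and the sum of their pairwise linking
numbers is $(\cro(E(a))-|I|)/2$.
\end{lemma}

\begin{proof}
If $\Delta_i'=\Delta_i$ for all $i$, then $L'$ is obtained from $E$ by
inserting full twists at the sites. In this diagram no component crosses
itself and all crossings are positive, so the lemma holds. Moreover, the two
strands through each $\Delta_i$ belong to different components.

The disks $\Delta_i$ and $\Delta_i'$ meet $M$ in pairs of pants. These are
incompressible, since their boundary curves are non-zero in $H_1(M)$. In
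case (T), the manifold $M$ fibers over the circle with fiber
$\Delta_1\cap M$. The incompressible surface $\Delta'_1\cap M$ is homologous
to the fiber up to sign, hence isotopic to it, and we are done.

In case (H), all these pairs of pants are isotopic to totally geodesic
surfaces \cite{Ad}. Each of the two systems consists of disjoint, pairwise
non-isotopic surfaces, so it can be moved to the geodesic position as a
whole \cite{Wa}. In every cusp all our surfaces have the same slope: the
meridian on $\kappa_a$ and the longitude on $c_i$. Thus two distinct ones do
not meet far out in the cusps. They cannot meet in a closed geodesic either,
since a thrice-punctured sphere has no simple closed geodesics. So any two
of these surfaces are equal or disjoint.

We now replace $\Delta_i$ by $\Delta'_i$ for one $i\in I$ at a time. We check
that each step preserves the two properties in the lemma, and also the
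property that the two strands through each disk in use belong to different
components.

If $\Delta_i\ne\Delta_i'$, then $\Delta_i\cup\Delta'_i$ is a sphere disjoint
from the other disks in use. It bounds a ball which the link enters twice
through $\Delta_i$ and leaves twice through $\Delta'_i$. By the flype
isotopy, moving the half-twist from $\Delta_i$ to $\Delta'_i$ has the same
effect as rotating this ball through the angle $\pi$, so that the two
entries are exchanged and the two exits are exchanged.

Two components of the link meet the sphere. Each consists of an inner arc
and an outer arc, and the rotation exchanges the inner arcs. A trivial knot
is not a sum of non-trivial knots, so all four arcs are unknotted and the
new components are unknotted too. Two strands lying on the same side of the
sphere belong to different components after the rotation if and only if they
did so before. This preserves the property concerning the disks. It also
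preserves the sum of the linking numbers, as we see by counting signed
crossings in a diagram in which the ball projects to a disk containing only
the inner tangle.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th3}}\label{s5}

\subsection{From knotoids to links}\label{s51}
Let $D$ be a knotoid diagram in the annulus $A$ as in Section~\ref{s32}, and
let $\theta$ be its theta-curve. The exterior of $\theta$ is the exterior of
the arc represented by $D$ in $A\times[0,1]$. Here $e_+$ and $e_-$ are formed
by the vertical rays issuing upwards and downwards from the endpoints.

Following \cite[Section 7.5]{Tu}, glue the two boundary circles of $A$,
matching the ends of the arc. This gives a homologically non-trivial knot in
a thickened torus. Identify the thickened torus with the exterior of a Hopf
link. Together with the Hopf link, our knot forms a non-split link
$\Lambda(D)\subset S^3$. Let $\mu$ be the meridian of its component coming
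from $D$.

The vertical annulus along which we glued meets the exterior of $\Lambda(D)$
in a pair of pants $F$. One boundary curve of $F$ is $\mu$, and the other two
are homologically non-trivial in the thickened torus. Cutting the exterior
of $\Lambda(D)$ along $F$, we recover the exterior of $\theta$. The crossing
disks of the twists of $D$ are disjoint from $F$.

\subsection{Proof of Theorem \ref{th1}: finding the twists}\label{s52}
By \eqref{sub},
$$\cro(k\kappa_a^\bullet)\le\cro(k)+\cro(\kappa_a)\le\cro(k)+\cro(E(a)).$$
So it suffices to show that $\cro(k\kappa_a^\bullet)\ge\cro(k)+\cro(E(a))$
when all the $a_i$ are large.

Suppose not. Then there is a sequence of tuples $a=a^\nu$ with
$\min_i a_i\to\infty$, and there are diagrams $D_\nu$ of $k\kappa_a^\bullet$
such that
\begin{equation}\label{less}
\cro(D_\nu)<\cro(k)+\cro(E(a)).
\end{equation}
By Lemma \ref{le2}, these diagrams are $N$-simple for a fixed $N$. By
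\eqref{sig}, their numbers of crossings tend to infinity. We pass to a
subsequence as in Section~\ref{s33}. Using the same gluing for all $\nu$, we
obtain the links $\Lambda(D_\nu)$ from $\Lambda(D_*)$ by full twists along
fixed crossing disks. Thus Lemma~\ref{le3} applies to them.

Fix a large $\nu$. Write $D=D_\nu$, $\kappa=\kappa_a$, and
$\theta=t(k\kappa^\bullet)$, and let $X$ be the exterior of $\Lambda(D)$. The
knot $\kappa$ is tied as a local knot in $e_0$, hence in $\Lambda(D)$. It is
a hyperbolic knot or a torus knot. Therefore $X$ has a JSJ piece $Q$ which is
a copy of the exterior of $\kappa$, see \cite{Bu}. The meridian of $\kappa$
is homologous to $\mu$ in $X$, and it generates $H_1(Q)$.

In case (H), the circles $c_1,\dots,c_m\subset Q$ are exactly the primitive
closed geodesics of length less than $\varepsilon$, provided that
$\varepsilon$ was chosen small and $\nu$ large. In case (T), the circle $c_1$
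is the singular fiber of order $a_1$. By Lemma~\ref{le3}, after an isotopy of
$Q$ in $X$, the circles $c_i$ are crossing circles of $m$ distinct twists of
$D$. Let $\Delta'_i$ be the crossing disks of these twists.

Let $Y$ be obtained from $X$ by removing open tubular neighborhoods of the
$c_i$. It is irreducible, and $Q\cap Y$ is a copy of $M$. The torus
$T=\partial Q$ is incompressible in $Y$. So are the disjoint pairs of pants
$F$ and $\Delta_i'\cap Y$, because their boundary curves are non-zero in
$H_1(X)$. Isotope $T$ in $Y$ so that it meets these pairs of pants in as few
curves as possible. Each curve of intersection is then essential in both
surfaces, so it is parallel in its pair of pants to a boundary curve.

All curves on $T$ are homologous in $X$ to multiples of $\mu$. Hence the
curves of $T\cap F$ are parallel in $F$ to $\mu$.

No curve of $T\cap\Delta_i'$ is parallel in $\Delta'_i\cap Y$ to $c_i$.
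Otherwise the one nearest to $c_i$ would cut off an annulus in $M$ joining
$T$ to the longitude of $c_i$. In case (H) there are no essential annuli in
$M$. In case (T) such an annulus would be vertical, whereas the longitude of
$c_1$ is not a fiber.

It follows that every component of $F\cap M$ or $\Delta'_i\cap M$ not
adjacent to $c_i$ is an annulus whose boundary curves lie on $T$ and are
homologous to $\pm\mu$. Such an annulus is boundary-parallel in $M$. This is
clear in case (H). In case (T), the boundary curves of an essential annulus
would be fibers, and these are homologous to $\pm2a_1\mu$. A
boundary-parallel annulus would allow us to reduce the number of curves of
intersection, so there are no such components.

We conclude that $Q\cap F=\emptyset$, and that $\Delta'_i-\Int Q$ consists of
two disks, each meeting $\Lambda(D)$ once.

\subsection{Proof of Theorem \ref{th1}: counting the crossings}
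Cutting along $F$, we may regard $Q$ as a submanifold of $S^3-\theta$. As $Q$
is not a solid torus, $V=S^3-\Int Q$ is a solid torus, and $\theta\subset V$.
By the Gordon--Luecke theorem \cite{GL}, the meridian of $V$ is the meridian
of $\kappa$ on $\partial Q$. So we may identify the core of $V$ with
$\kappa$, oriented in the direction of $e_0$.

The disks $\Delta_i'$ meet $V$ in $2m$ meridian disks. Each of these meets
$\theta$ in a single point, which lies on $e_0$. Taking the core to pass once
through each of them, we can also regard the $\Delta'_i$ as disjoint crossing
disks for $\kappa$ bounded by the $c_i$.

The $2m$ meridian disks cut $V$ into $2m$ balls. One ball contains the circle
$\theta_0$ and the two end segments of $e_0$. Joining these segments by an arc
on the boundary of the ball, we obtain the theta-curve of a knotoid $k_*$.
Each of the other balls meets $\theta$ in a single arc. Closing these arcs in
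the same way, we obtain knots $J_1,\dots,J_{2m-1}$. The theta-curve $\theta$
arises from $\kappa$ by inserting the contents of the balls into the $2m$ arcs
of $\kappa$. Hence
$$k\,\kappa^\bullet=k_*\,J_1^\bullet\cdots J_{2m-1}^\bullet\,\kappa^\bullet .$$
By the cancellation property in Section~\ref{s21},
\begin{equation}\label{prod}
k=k_*\,J_1^\bullet\cdots J_{2m-1}^\bullet .
\end{equation}

For each $i\in I$, erase one crossing from the twist of $D$ whose disk is
$\Delta'_i$. This gives a multi-knotoid diagram $D'$, formed by a segment and
some closed components, with $\cro(D')=\cro(D)-|I|$. In space we have made
negative half-twists along these disks. So the graph represented by $D'$
arises from the link $L'$ of Lemma~\ref{le4} by inserting the contents of the
same balls into the $2m$ arcs of $L'$.

We first count the self-crossings of the components of $D'$. The components
of $L'$ are unknotted. Therefore the segment of $D'$, taken by itself,
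represents the product of $k_*$ with some of the $J_j^\bullet$. Each closed
component represents the sum of some of the other $J_j$, and every $J_j$
occurs exactly once. By \eqref{sub} and \eqref{prod}, the total number of
self-crossings is at least $\cro(k)$.

Now consider two different components of $D'$, and let $\ell$ be the linking
number of the corresponding components of $L'$. If both are closed, they
cross at least $2|\ell|$ times. Suppose that one is the segment and the other
is a closed component $\beta$. The signed number of crossings where the
segment passes over $\beta$ is the linking number of $\beta$ with the closure
of the segment by an underpass. The signed number of crossings where it
passes under $\beta$ is the linking number with the closure by an overpass.
Both numbers equal $\ell$, because $\theta_0$ lies in a ball disjoint from
$\beta$. So these two components also cross at least $2|\ell|$ times. By
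Lemma~\ref{le4}, the number of crossings between different components of $D'$
is at least $\cro(E(a))-|I|$.

Adding the two counts, we obtain
$$\cro(D)=\cro(D')+|I|\ge\cro(k)+\cro(E(a)).$$
This contradicts \eqref{less} and proves Theorem~\ref{th1}. \qed

\subsection{Proof of Theorem \ref{th3}}
Put $f(n)=\cro(K_n)-2n$. Drawing the twists in a fixed diagram, we see that
$f$ is bounded above. The argument leading to \eqref{sig} shows that
$\sigma(K_n)-2n$ is bounded below. So $f$ is bounded, and by Lemma~\ref{le1}
all minimal diagrams of the knots $K_n$ are $N$-simple for a fixed $N$.

Suppose that $f(n+1)>f(n)$ for infinitely many $n$. Choose minimal diagrams
of these $K_n$ and pass to a subsequence as in Section~\ref{s33}. For small
$\varepsilon$ and large $n$, the knot $K_n$ is hyperbolic, and $c$ is the only
primitive closed geodesic of length less than $\varepsilon$ in its
complement. By Lemma~\ref{le3}, $c$ is isotopic in the complement of $K_n$ to
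the crossing circle of a twist in our diagram. Adding two crossings to this
twist gives a diagram of $K_{n+1}$. Hence $f(n+1)\le f(n)$, a contradiction.

Thus the bounded integer-valued function $f$ is eventually non-increasing,
and so it is eventually constant. \qed

\subsection{Remarks}
1. By mirror reflection, the theorems also hold for negative twists. Since
$k$ is arbitrary, Theorem~\ref{th1} can be applied repeatedly. It gives
additivity for the product of $k$ with any number of knots from admissible
families or their mirror images, provided that the twists of each factor are
long enough relative to the preceding factors.

2. The number $a_0$ in Theorem~\ref{th1} is obtained by passing to
subsequences. It would be interesting to know whether
$\cro(J+T(2,n))=\cro(J)+n$ holds as soon as $n$ exceeds a fixed multiple of
$\cro(J)$.

3. The signature argument of Section~\ref{s3} is what confines us to twists
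of one sign on two strands running in the same direction. An analogue of
Lemma~\ref{le1} for full twists on more strands would be the first step
towards Theorem~\ref{th2} for the torus knots $T(p,q)$ with $p$ fixed and $q$
large.

\end{document}
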